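\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\len}{\operatorname{len}}

\begin{document}

\title[Critical exponents and the marked length spectrum]{Critical exponents of normal subgroups, simple closed geodesics, and the marked length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma_0$ be a torsion-free convex cocompact group of isometries of a pinched Hadamard manifold, with critical exponent $\delta_0>0$. The exponent $\delta_\Gamma$ of a non-trivial normal subgroup lies in $(\delta_0/2,\delta_0]$. Near the upper endpoint it is governed by a Kazhdan distance, which forgets the geometry. We determine its behaviour at the lower endpoint: for every such $\Gamma$, the difference $\delta_\Gamma-\delta_0/2$ is uniformly comparable to a quantity computed from the simple closed geodesics of the cover. For the normal closure of $g^k$ it has exact order $e^{-\delta_0k\ell(g)/4}$. Hence the critical exponents of the normal subgroups determine the marked length spectrum, and they determine a closed negatively curved surface up to isometry. The proofs rest on a criterion for the convergence of weighted series over normal subgroups, which also applies to the bottom of the spectrum.
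\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a pinched Hadamard manifold, that is, a complete simply connected Riemannian manifold with sectional curvatures in a compact subset of $(-\infty,0)$. The \emph{critical exponent} $\delta_\Gamma$ of a discrete group of isometries $\Gamma$ is the infimum of the $s\ge0$ for which $\sum_{\gamma\in\Gamma}e^{-sd(o,\gamma o)}$ converges, where $o\in X$. Throughout, $\Gamma_0$ is a non-elementary, torsion-free, convex cocompact group of isometries of $X$, and $\delta_0=\delta_{\Gamma_0}$. A normal subgroup $\Gamma\unlhd\Gamma_0$ gives a regular cover $M_\Gamma=X/\Gamma$ of $M_0=X/\Gamma_0$. If $\Gamma$ is non-trivial, then by a theorem of Roblin \cite{Roblin}
\[
\delta_0/2<\delta_\Gamma\le\delta_0 .
\]

One would like to know what the position of $\delta_\Gamma$ in this interval says about the cover. For the upper endpoint this was answered by Dougall \cite{Dougall}. The exponents of a family of normal subgroups stay away from $\delta_0$ exactly when the Kazhdan distances of the regular representations of the quotients stay away from $0$. This condition involves only the abstract groups. In this paper we treat the lower endpoint, and we find that it records the length of every closed geodesic of $M_0$.

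For $g\in\Gamma_0\setminus\{1\}$, write $\ell(g)$ for the translation length of $g$, and $\ell^\#(g)$ for that of its primitive root in $\Gamma_0$. The function $\ell$ is the \emph{marked length spectrum}. Each $\gamma\in\Gamma\setminus\{1\}$ determines a closed geodesic $c:\mathbb R/\ell(\gamma)\mathbb Z\to M_\Gamma$. Given $D>0$, we call $\gamma$ \emph{$D$-simple} if
\[
d(c(s),c(s'))\ge\min\{D,|s-s'|\}\quad\text{for all }s,s',
\]
where $|s-s'|$ is the distance in $\mathbb R/\ell(\gamma)\mathbb Z$. So $c$ is simple, and different strands of $c$ stay $D$ apart. This depends only on the $\Gamma_0$-conjugacy class $[\gamma]$. A shortest closed geodesic of $M_\Gamma$ is isometrically embedded, and so it is $D$-simple for every $D$. We write $\sys(M_\Gamma)$ for its length. Define
\[
P_{\Gamma,D}(t)=\sum_{\substack{[\gamma]\subset\Gamma\\ D\text{-simple}}}\ell^\#(\gamma)\,e^{-(\delta_0/2+t)\ell(\gamma)},
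\qquad
\tau_D(\Gamma)=\inf\{t>0: P_{\Gamma,D}(t)\le t^2\}.
\]
Our main theorem says that $\tau_D$ plays the part of the Kazhdan distance at the lower endpoint.

\begin{theorem}\label{main}
For each $D>0$ there are $c_1,c_2>0$ such that every non-trivial normal subgroup $\Gamma\unlhd\Gamma_0$ satisfies
\[
c_1\,\tau_D(\Gamma)\le\delta_\Gamma-\frac{\delta_0}{2}\le c_2\,\tau_D(\Gamma).
\]
In particular, for any collection $\mathcal N$ of non-trivial normal subgroups,
\[
\inf_{\Gamma\in\mathcal N}\delta_\Gamma>\frac{\delta_0}2\quad\text{if and only if}\quad\inf_{\Gamma\in\mathcal N}\tau_D(\Gamma)>0 .
\]
\end{theorem}

No condition on the abstract groups can take the place of $\tau_D$ here; see Remark \ref{example}. Keeping a single term of $P_{\Gamma,D}$ makes Roblin's inequality quantitative.

\begin{corollary}\label{systole}
There is $c>0$ such that $\delta_\Gamma\ge\delta_0/2+c\,e^{-\delta_0\sys(M_\Gamma)/4}$ for every non-trivial $\Gamma\unlhd\Gamma_0$.
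\end{corollary}

This bound is attained, up to a constant, along the powers of any element. Write $\ncl{g}$ for the normal closure of $g$ in $\Gamma_0$.

\begin{theorem}\label{powers}
There is $c>0$, and for each $g\in\Gamma_0\setminus\{1\}$ there is $C_g$, such that for all $k\ge1$,
\[
c\,e^{-\delta_0k\ell(g)/4}\le\delta_{\ncl{g^k}}-\frac{\delta_0}2\le C_g\,e^{-\delta_0k\ell(g)/4}.
\]
Consequently
\[
\ell(g)=-\frac4{\delta_0}\lim_{k\to\infty}\frac1k\log\Big(\delta_{\ncl{g^k}}-\frac{\delta_0}2\Big).
\]
\end{theorem}

\begin{corollary}\label{rigidity}
Let $\Gamma_0$ also act convex cocompactly on a pinched Hadamard manifold $X'$, with exponents $\delta'_\Gamma$, $\delta_0'$ and marked length spectrum $\ell'$. The following are equivalent.
\begin{enumerate}[(a)]
\item $\delta_0\ell=\delta_0'\ell'$.
\item $\delta_\Gamma/\delta_0=\delta'_\Gamma/\delta_0'$ for all $\Gamma\unlhd\Gamma_0$.
\item The ratio of $\delta_\Gamma-\delta_0/2$ to $\delta'_\Gamma-\delta'_0/2$ is bounded above and below by positive constants, over all non-trivial $\Gamma\unlhd\Gamma_0$.
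\end{enumerate}
In particular, $\delta_\Gamma=\delta'_\Gamma$ for all $\Gamma\unlhd\Gamma_0$ if and only if $\ell=\ell'$.
\end{corollary}

The rigidity theorems of Otal and Croke \cite{Otal,Croke}, and of Hamenst\"adt and Besson--Courtois--Gallot \cite{Ham,BCG}, now give the following.

\begin{corollary}
Let $M_0$ and $M_0'$ be closed negatively curved manifolds whose fundamental groups are identified, and suppose that corresponding regular covers have equal critical exponents. If $M_0$ is a surface, or is locally symmetric, then $M_0$ and $M_0'$ are isometric.
\end{corollary}

We do not prove this for all closed negatively curved manifolds. By Corollary \ref{rigidity}, that statement is equivalent to the Burns--Katok conjecture that the marked length spectrum determines the manifold.

The proofs use no symbolic coding. We compare the Poincar\'e series of $\Gamma$ with a generating function of planar trees. The lower bound comes from a quadratic inequality that the series satisfies. For the upper bound we cut a geodesic loop into pieces indexed by a non-crossing partition. Both arguments work for general weights, and so they apply to the Laplacian as well.

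\section{History and background}

Write $\lambda_0(M)$ for the bottom of the spectrum of the Laplacian on $M$. In real hyperbolic space, with $M_0$ closed and $\delta_\Gamma\ge\delta_0/2$, the formula of Elstrodt, Patterson and Sullivan \cite{Sullivan} can be written in two ways:
\begin{equation}\label{EPS}
\lambda_0(M_\Gamma)=\delta_\Gamma(\delta_0-\delta_\Gamma),\qquad \lambda_0(X)-\lambda_0(M_\Gamma)=(\delta_\Gamma-\delta_0/2)^2 .
\end{equation}
The first form links the upper endpoint to the amenability criteria of Kesten \cite{Kesten} and Brooks \cite{Brooks}, and to Sunada's two-sided comparison of $\lambda_0(M_\Gamma)$ with a squared Kazhdan distance \cite{Sunada}. The corresponding theory for critical exponents, which does without \eqref{EPS}, is due to Roblin \cite{Roblin}, Stadlbauer \cite{Stadlbauer}, Dougall and Sharp \cite{DS} and Dougall \cite{Dougall}. It was extended to arbitrary subgroups and to Gromov hyperbolic spaces by Coulon, Dal'Bo and Sambusetti \cite{CDS} and by Coulon, Dougall, Schapira and Tapie \cite{CDST}.

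At the lower endpoint, the strict inequality for free groups is due to Grigorchuk \cite{Grig}. Falk and Stratmann \cite{FS} proved $\delta_\Gamma\ge\delta_0/2$ for Kleinian groups. Strictness was shown in various settings in \cite{Roblin,BMT,Jaerisch,MYJ,AC}. Fuchsian examples with $\delta_\Gamma\to\delta_0/2$ were given by Bonfert-Taylor, Matsuzaki and Taylor \cite{BMT}, and Gekhtman asked when such sequences exist \cite[Question 4.3]{GAGTA}. The quantitative results that we know of concern regular trees, where Grigorchuk's formula turns the problem into one about a random walk. There, Paschke's bound for the spectral radius \cite{Paschke} is the analogue of Corollary \ref{systole}, and upper bounds for small cancellation and random quotients were found by Champetier \cite{Champetier} and Ollivier \cite{Ollivier}.

Two ideas in our lower bound come from this literature. Summing over a conjugacy class is the method of \cite{Jaerisch,MYJ}, and multiplying conjugates together is used by Arzhantseva and Cashen \cite{AC}. We apply each operation to the output of the other, and this produces the square in the definition of $\tau_D$.

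It is known that the marked length spectrum is determined by its restriction to suitable subsets of the group; see Cantrell and Reyes \cite{CR} and Wan, Xu and Yang \cite{WXY}. Those results take individual lengths as data. Corollary \ref{rigidity} uses only one growth rate for each cover.

\section{Hyperbolic geometry, weights and Dehn systems}

Fix $o$ in the convex hull $\mathcal C$ of the limit set of $\Gamma_0$, and put $|g|=d(o,go)$. We write $[x,y]$ for the geodesic segment from $x$ to $y$, and
\[
(x|y)_p=\tfrac12\big(d(p,x)+d(p,y)-d(x,y)\big),\qquad (g|h)=(go|ho)_o .
\]
Thus $|gh|=|g|+|h|-2(g^{-1}|h)$. Each $g\ne1$ has an axis $A_g\subset\mathcal C$, and $\ell(g)\ge\sys(M_0)>0$. We fix $\Delta\ge1$ for which the following standard facts hold.
\begin{enumerate}[({H}1)]
\item Geodesic triangles are $\Delta$-slim. Moreover, $(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\Delta$ and $(x|y)_p\le d(p,[x,y])\le(x|y)_p+\Delta$.
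\item Every point of $\mathcal C$ is within $\Delta$ of the orbit $\Gamma_0o$.
\item For $g\ne1$ and $x\in X$, we have $0\le\ell(g)+2d(x,A_g)-d(x,gx)\le\Delta$.
\end{enumerate}
By convexity of the metric, $[x,y]$ lies within $d(x,x')$ of $[x',y]$. We also use Coornaert's estimate \cite{Coornaert},
\begin{equation}\label{count}
\#\{g\in\Gamma_0:|g|\le r\}\asymp e^{\delta_0r}\qquad(r\ge0).
\end{equation}
The constants $c,C$, and those implied by $\asymp$, may change from line to line. They never depend on the normal subgroup. For $\Gamma\unlhd\Gamma_0$ put
\[
\Gamma[r]=\{\gamma\in\Gamma\setminus\{1\}: d(o,A_\gamma)\le r\}.
\]

\begin{lemma}\label{classes}
Uniformly over $\gamma\ne1$ and over $s\ge0$ in a bounded set,
\[
\sum_{\gamma'\in[\gamma]\cap\Gamma_0[\Delta]}e^{-s|\gamma'|}\asymp\ell^\#(\gamma)e^{-s\ell(\gamma)} .
\]
\end{lemma}

\begin{proof}
Each $\gamma'$ in the sum has $\ell(\gamma)\le|\gamma'|\le\ell(\gamma)+2\Delta$, so we need only count the terms. Let $\gamma_0$ be the primitive root of $\gamma$. The terms $h^{-1}\gamma h$ correspond to the cosets $\langle\gamma_0\rangle h$ with $d(ho,A_\gamma)\le\Delta$. Each coset is within $\Delta$ of a subset of the circle $A_\gamma/\langle\gamma_0\rangle$ of length at most $2\Delta$, and these subsets cover the circle by (H2). So there are at least $\ell^\#(\gamma)/2\Delta$ cosets. Each coset has a representative within $\Delta$ of a fixed segment of length $\ell^\#(\gamma)\ge\sys(M_0)$, so there are at most $C\ell^\#(\gamma)$.
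\end{proof}

\begin{definition}
An \emph{$L$-weight} is a function $w:\Gamma_0\to(0,\infty)$ such that $w(g^{-1})=w(g)$ and
\[
\big|\log w(gh)-\log w(g)-\log w(h)\big|\le L\big(1+(g^{-1}|h)\big)\quad\text{for all }g,h\in\Gamma_0 .
\]
\end{definition}

For example, $e^{-s|g|}$ is an $L$-weight when $0\le2s\le L$. Taking $g=h=1$, and then $h=g^{-1}$, shows that $|\log w(g)|\le L(1+|g|)$. Hence multiplying $g$ on either side by an element of bounded length changes $w(g)$ by a bounded factor. We write $(w*v)(g)=\sum_hw(h)v(h^{-1}g)$.

The next definition is a geometric form of a Dehn presentation for $\Gamma_0/\Gamma$.

\begin{definition}
A \emph{Dehn system} for $\Gamma\unlhd\Gamma_0$ is a set $\mathcal R\subset\Gamma$, together with a function $K:\mathcal R\to[0,\infty)$, such that:
\begin{itemize}
\item $|\rho|>4K(\rho)$ for all $\rho\in\mathcal R$;
\item for every $\gamma\in\Gamma\setminus\{1\}$ there are $a\in\Gamma_0$, $\rho\in\mathcal R$, and points $x\in[o,\gamma o]$, $y\in[x,\gamma o]$, with $d(x,ao)\le K(\rho)$ and $d(y,a\rho o)\le K(\rho)$.
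\end{itemize}
\end{definition}

In this situation, deleting $\rho$ shortens $\gamma$:
\begin{equation}\label{shorten}
|a\rho^{-1}a^{-1}\gamma|\le|a|+d(a\rho o,\gamma o)\le|\gamma|-d(x,y)+2K(\rho)\le|\gamma|-|\rho|+4K(\rho)<|\gamma| .
\end{equation}

\section{Statement of main results}

Theorems \ref{main} and \ref{powers} will be deduced from the following criterion.

\begin{theorem}\label{series}
For each $L$ there is $C$ such that the following hold for every non-trivial $\Gamma\unlhd\Gamma_0$ and every $L$-weight $w$.
\begin{enumerate}[(i)]
\item If $\sum_{\gamma\in\Gamma}w(\gamma)<\infty$, then $Z=\sum_{g\in\Gamma_0}w(g)^2$ is finite, and
\[
\min\Big\{1,\sum_{\gamma\in\Gamma[\Delta]}w(\gamma)\Big\}\le\frac C{Z^2}.
\]
\item Let $v$ be an $L$-weight and let $B>0$ satisfy
\[
w\le v,\qquad w*v\le Bv,\qquad\Big(\sum_{g\in\Gamma_0}w(g)v(g)\Big)^2\le B .
\]
If $\Gamma$ has a Dehn system with $CB\sum_{\rho\in\mathcal R}e^{CK(\rho)}v(\rho)\le1$, then $\sum_{\gamma\in\Gamma}w(\gamma)<\infty$.
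\end{enumerate}
\end{theorem}

Taking the weights to be Green functions gives a spectral counterpart of Theorem \ref{powers}. Let $p_t$ be the heat kernel of $X$, and put $G_\lambda(x,y)=\int_0^\infty e^{\lambda t}p_t(x,y)\,dt$.

\begin{theorem}\label{laplace}
Suppose that $M_0$ is closed. For $g\in\Gamma_0\setminus\{1\}$ the limit $\ell_G(g)=-\lim_{k}\frac1k\log G_{\lambda_0(X)}(o,g^ko)$ exists, and
\[
\ell_G(g)=-\lim_{k\to\infty}\frac1k\log\big(\lambda_0(X)-\lambda_0(M_{\ncl{g^k}})\big).
\]
\end{theorem}

\begin{remark}
By Theorems \ref{powers} and \ref{laplace}, the second identity in \eqref{EPS} can hold for all non-trivial $\Gamma\unlhd\Gamma_0$, even up to multiplicative constants, only if $2\ell_G=\delta_0\ell$. We do not know whether this equality forces $X$ to be a symmetric space.
\end{remark}

\section{Construction of Dehn systems}

We first show that the $D$-simple elements form a Dehn system whenever the cover has no short loops.

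\begin{lemma}\label{simple}
For each $D>0$ there are $K$ and $\sigma$ with the following property. If $\Gamma\unlhd\Gamma_0$ is non-trivial and $\sys(M_\Gamma)\ge\sigma$, then the $D$-simple elements of $\Gamma[\Delta]$, with the constant function $K$, form a Dehn system for $\Gamma$.
\end{lemma}

\begin{proof}
Since the curvature is bounded above by a negative constant, there are $E_0$ and $H$ such that any bi-infinite broken geodesic with sides of length at least $E_0$ and angles at least $\pi/2$ is within Hausdorff distance $H$ of a geodesic line. Put
\[
E=E_0+2D+4H,\qquad K=E+H+\Delta,\qquad\sigma=5K .
\]
Non-trivial elements of $\Gamma$ move every point by at least $\sigma>4K$, which gives the first condition.

Let $\gamma\in\Gamma\setminus\{1\}$. Consider the triples $(x,y,\rho)$ with $x\in[o,\gamma o]$, $y\in[x,\gamma o]$, $\rho\in\Gamma\setminus\{1\}$ and $d(\rho x,y)\le E$. One such triple is $(o,\gamma o,\gamma)$. By compactness and discreteness we may choose one for which $I=[x,y]$ is shortest. The length of $I$ is at least $\sigma-E\ge E$. We have
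\begin{equation}\label{apart}
d(I,\eta I)\ge E\quad\text{for all }\eta\in\Gamma\setminus\{1\}.
\end{equation}
Indeed, otherwise $d(\eta x',y')<E$ for some interior points $x',y'$ of $I$, and one of $(x',y',\eta)$ and $(y',x',\eta^{-1})$ would contradict minimality.

By \eqref{apart}, the segment $J=[y,\rho x]$ has length exactly $E$ and realises the distance from $I$ to $\rho I$. So it meets both segments at angles of at least $\pi/2$. The broken geodesic $\bigcup_{i\in\mathbb Z}\rho^i(I\cup J)$ is therefore within Hausdorff distance $H$ of a line. This line is $\rho$-invariant, so it is $A_\rho$.

We claim that $d(A_\rho,\eta A_\rho)\ge D$ for all $\eta\in\Gamma\setminus\langle\rho\rangle$; this implies that $\rho$ is $D$-simple. Suppose not. After multiplying $\eta$ on both sides by powers of $\rho$, we find $u,u'\in I\cup J$ with $d(u,\eta u')<D+2H$. If both points lie in $J$, then $d(u,\eta u)<E+D+2H<\sigma$, which is impossible. If just one lies in $J$, move it to the nearer endpoint of $J$, which belongs to $I$ or to $\rho I$. In either remaining case we get $d(I,\eta'I)<D+2H+E/2\le E$ for some $\eta'\in\Gamma\setminus\langle\rho\rangle$. This contradicts \eqref{apart}, and the claim follows.

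Finally, $x$ is within $H$ of a point of $A_\rho$, and that point is within $\Delta$ of some $ao$. The element $\rho'=a^{-1}\rho a$ is $D$-simple and lies in $\Gamma[\Delta]$. We have $d(x,ao)\le H+\Delta$ and $d(y,a\rho'o)=d(y,\rho ao)\le K$.
\end{proof}

For the groups $\ncl{g^k}$ we use small cancellation theory. The group $\Gamma_0$ is word hyperbolic. Fix a finite generating set, and write $\len(R)$ for the length of a word $R$. A set of words $\mathcal W$ is \emph{symmetrised} if it is closed under inversion and cyclic permutation. A prefix $U$ of $R\in\mathcal W$ is an \emph{$\epsilon$-piece} if there are $R'\in\mathcal W$, a prefix $U'$ of $R'$, and words $Y_1,Y_2$ of length at most $\epsilon$, such that $U'=Y_1UY_2$ and $Y_1RY_1^{-1}\ne R'$ in $\Gamma_0$. The following is Olshanskii's form of the Greendlinger lemma \cite[Lemma 6.6]{Olsh}, with the constants of \cite[Lemma 4.4]{OOS}.

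\begin{proposition}[Olshanskii]\label{Greendlinger}
There is $\epsilon>0$, depending only on $\Gamma_0$ and the generating set, with the following property. Let $0<\mu\le1/100$, and let $\mathcal W$ be a finite symmetrised set of geodesic words. Suppose that each $R\in\mathcal W$ has $\len(R)>10^6\epsilon/\mu$, and that its $\epsilon$-pieces are shorter than $\mu\len(R)$. Then every geodesic word representing a non-trivial element of $\ncl{\mathcal W}$ has a subword equal in $\Gamma_0$ to $Y_1R_1Y_2$, where $\len(Y_1),\len(Y_2)\le\epsilon$, and $R_1$ is a prefix of some $R\in\mathcal W$ with $\len(R_1)>(1-23\mu)\len(R)$.
\end{proposition}

\begin{lemma}\label{powerDehn}
For each $g\ne1$ there are a constant $K$ and a finite set $\Phi\subset\Gamma_0$ such that, for all large $k$, the set $\{h^{-1}g^{\pm k}h:h\in\Phi\}$ with the constant function $K$ is a Dehn system for $\ncl{g^k}$.
\end{lemma}

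\begin{proof}
We may assume that $g$ is primitive. In this proof, ``bounded'' means bounded independently of $k$. Take a shortest word representing a conjugate of $g^k$, and let $\mathcal W$ consist of the cyclic permutations of this word and of its inverse. These words are geodesic, and their common length $m$ tends to infinity with $k$. For $R\in\mathcal W$, the bi-infinite path through $1$ labelled by the powers of $R$ is an $m$-local geodesic. For large $k$ it is therefore a quasi-geodesic with bounded constants \cite[III.H.1.13]{BH}. By the Morse lemma, its image under the orbit map lies within a bounded distance of the axis $A_R$. In particular $d(o,A_R)$ is bounded, and so $R=h^{-1}g^{\pm k}h$ with $h$ in a fixed finite set $\Phi$.

Let $U$ be an $\epsilon$-piece, with $R,R',Y_1$ as in the definition. The lines $Y_1A_R$ and $A_{R'}$ both pass within a bounded distance of $Y_1o$ and of $Y_1Uo$. By discreteness, distinct translates of $A_g$ can stay a bounded distance apart only along segments of bounded length. So if $U$ is long enough, then $Y_1A_R=A_{R'}$. In that case $Y_1RY_1^{-1}$ and $R'$ translate this line by the same distance, and both do so in the direction from $Y_1o$ to $Y_1Uo$. As $\Gamma_0$ is torsion-free, they are equal, which is excluded. Hence all $\epsilon$-pieces are shorter than a constant $P$, and we may take $P>10^6\epsilon$.

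For large $k$, Proposition \ref{Greendlinger} applies with $\mu=P/m$. Given $\gamma\in\ncl{g^k}\setminus\{1\}$, it gives a geodesic word $W_1UW_2$ for $\gamma$ with $U=Y_1R_1Y_2$, where $R_1$ omits fewer than $23P$ letters of $R$. Put $a=W_1Y_1$ and $\rho=R$. Then $ao$ and $a\rho o$ are at bounded distance from $W_1o$ and $W_1Uo$ respectively. By the Morse lemma, these two points are at bounded distance from points $x\in[o,\gamma o]$ and $y\in[x,\gamma o]$. This gives $K$, and $|\rho|\ge k\ell(g)>4K$ for large $k$.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{powers} and \ref{laplace}}

In this section we assume Theorem \ref{series}.

\subsection{Critical exponents}
Let $P_\Gamma(t)$ be the series defined like $P_{\Gamma,D}(t)$, but with the sum taken over all non-trivial classes $[\gamma]\subset\Gamma$.

\begin{proposition}\label{exponential}
There is $C_0\ge1$ such that the following hold for every non-trivial $\Gamma\unlhd\Gamma_0$ and every $0<t\le1$.
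\begin{enumerate}[(a)]
\item If $\delta_\Gamma<\delta_0/2+t$, then $\min\{1,P_\Gamma(t)\}\le C_0t^2$.
\item If $\Gamma$ has a Dehn system with $C_0\sum_{\rho\in\mathcal R}e^{C_0K(\rho)-(\delta_0/2+t)|\rho|}\le t^2$, then $\delta_\Gamma\le\delta_0/2+2t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $v(g)=e^{-(\delta_0/2+t)|g|}$ and $w(g)=e^{-(\delta_0/2+2t)|g|}$. Both are $(\delta_0+4)$-weights, and $w\le v$. By \eqref{count} we have $\sum v^2\asymp\sum wv\asymp1/t$. Part (a) follows from Theorem \ref{series}(i), applied to $v$, and Lemma \ref{classes}.

Part (b) follows from Theorem \ref{series}(ii) once we show that $w*v\le Ct^{-2}v$. Fix $g$. For $h\in\Gamma_0$ put $p=(h|g)$ and $u=|h|-p$. Then $|h^{-1}g|=|g|-p+u$, so
\[
w(h)v(h^{-1}g)=v(g)\,e^{-tp}\,e^{-(\delta_0+3t)u}.
\]
Let $z\in[o,go]$ be at distance $p$ from $o$. By (H1), $(ho|z)_o\ge p-\Delta$, which means that $d(ho,z)\le u+2\Delta$. By (H2) and \eqref{count}, at most $Ce^{\delta_0j}$ elements $h$ have $p\in[i,i+1)$ and $u\in[j,j+1)$. Hence
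\[
(w*v)(g)\le Cv(g)\sum_{i,j\ge0}e^{-ti-3tj}\le Ct^{-2}v(g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\varepsilon=\delta_\Gamma-\delta_0/2$ and $\tau=\tau_D(\Gamma)$. The functions $P_{\Gamma,D}\le P_\Gamma\le P_{\Gamma_0}$ are non-increasing, and by Lemma \ref{classes} the last is finite for $t>\delta_0/2$. So $\tau$ is bounded above independently of $\Gamma$. The term of a shortest closed geodesic shows that
\begin{equation}\label{oneterm}
\tau^2\ge\sys(M_0)\,e^{-(\delta_0/2+\tau)\sys(M_\Gamma)} .
\end{equation}
In particular $\tau>0$.

We begin with the lower bound. Put $t_0=1/(2\sqrt{C_0})$. If $\varepsilon\ge t_0$, the bound holds because $\tau$ is bounded. Otherwise, let $\max\{\varepsilon,0\}<t\le t_0$. Since $C_0t^2<1$, Proposition \ref{exponential}(a) gives
\[
P_{\Gamma,D}(\sqrt{C_0}\,t)\le P_\Gamma(t)\le C_0t^2 .
\]
Hence $0<\tau\le\sqrt{C_0}\max\{\varepsilon,0\}$, as required.

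For the upper bound, take $K$ and $\sigma$ from Lemma \ref{simple}. If $\sys(M_\Gamma)<\sigma$, then \eqref{oneterm} bounds $\tau$ from below by a positive constant, and we are done because $\varepsilon\le\delta_0/2$. Otherwise, let $\mathcal R$ be the Dehn system of Lemma \ref{simple}. Let $t=A\tau$, where $A\ge2$ is a constant to be chosen. If $t>1$, then $\varepsilon\le\delta_0t/2$. If $t\le1$, then by Lemma \ref{classes},
\[
C_0\sum_{\rho\in\mathcal R}e^{C_0K-(\delta_0/2+t)|\rho|}\le C\,P_{\Gamma,D}(t)\le C\,P_{\Gamma,D}(2\tau)\le4C\tau^2,
\]
where $C$ does not depend on $A$. Choosing $A^2\ge4C$, we get $\varepsilon\le2A\tau$ from Proposition \ref{exponential}(b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{systole}]
Take $D=1$ and write $s=\sys(M_\Gamma)$. If $\tau s\le1$, then \eqref{oneterm} gives $\tau\ge ce^{-\delta_0s/4}$. Otherwise $\tau>1/s\ge(\delta_0/4)e^{-\delta_0s/4}$. Now apply Theorem \ref{main}.
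\end{proof}

\begin{proof}[Proof of Theorem \ref{powers}]
The systole of $M_{\ncl{g^k}}$ is at most $k\ell(g)$, so the lower bound follows from Corollary \ref{systole}. It is enough to prove the upper bound for large $k$. For the Dehn system of Lemma \ref{powerDehn}, the sum in Proposition \ref{exponential}(b) is at most $2\#\Phi\,e^{C_0K}e^{-\delta_0k\ell(g)/2}$. So the proposition applies with $t$ equal to a constant multiple of $e^{-\delta_0k\ell(g)/4}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigidity}]
Clearly (b) implies (c), and (c) implies (a) by Theorem \ref{powers}. For the remaining assertions it suffices to show that, for non-trivial $\Gamma$, the exponent $\delta_\Gamma$ is the abscissa of convergence $\delta^*$ of $\sum_{[\gamma]\subset\Gamma\setminus\{1\}}\ell^\#(\gamma)e^{-s\ell(\gamma)}$. Lemma \ref{classes} gives $\delta^*\le\delta_\Gamma$. Conversely, given $\gamma\in\Gamma\setminus\{1\}$, choose $bo$ within $\Delta$ of the point of $A_\gamma$ nearest to $o$. Then $\gamma'=b^{-1}\gamma b\in\Gamma[\Delta]$, and $|\gamma|\ge2|b|+|\gamma'|-C$ by (H3). Summing over $b$ and $\gamma'$ gives $\delta_\Gamma\le\max\{\delta_0/2,\delta^*\}$. Since $\delta_\Gamma>\delta_0/2$, we conclude that $\delta_\Gamma=\delta^*$.
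\end{proof}

\begin{remark}\label{example}
Whether $\inf_{\Gamma\in\mathcal N}\delta_\Gamma=\delta_0/2$ can depend on the action. Let $\Gamma_0=F*F'$ with $F$ and $F'$ free of rank two. Let $F_k$ be a decreasing sequence of finite index normal subgroups of $F$ with trivial intersection, and let $\Gamma_k$ be the kernel of $\Gamma_0\to(F/F_k)*F'$. If $\delta_F>\delta_0/2$, then $\delta_{\Gamma_k}\ge\delta_F$ stays away from $\delta_0/2$. Suppose instead that $\delta_F<\delta_0/2$. Every non-trivial element of $\Gamma_k$ has a syllable in $F_k$, so for large $k$ the set $F_k\setminus\{1\}$ is a Dehn system with a fixed constant $K$. The sum of $e^{-\delta_0|\rho|/2}$ over this set tends to $0$, and so $\delta_{\Gamma_k}\to\delta_0/2$ by Proposition \ref{exponential}(b). Both cases occur for Schottky actions on the hyperbolic plane: replace the generators of $F'$, respectively $F$, by high powers.
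\end{remark}

\subsection{The bottom of the spectrum}
Assume that $M_0$ is closed, and write $\lambda_0=\lambda_0(X)>0$. Let $\widetilde G_\lambda(x,y)$ equal $G_\lambda(x,y)$ when $d(x,y)\ge1$, and $1$ otherwise. By the Harnack inequality, moving $x$ or $y$ a distance $r$ changes $\log\widetilde G_\lambda$ by at most $C(1+r)$, uniformly for $\lambda\in[0,\lambda_0]$. We need the uniform Ancona inequality and the local limit theorem.

\begin{proposition}[Ledrappier--Lim \cite{LL}]\label{LLprop}
The function $G_{\lambda_0}$ is finite off the diagonal. Uniformly for $\lambda\in[0,\lambda_0]$ and $y\in[x,z]$, we have $\widetilde G_\lambda(x,z)\asymp\widetilde G_\lambda(x,y)\widetilde G_\lambda(y,z)$. For all $x$ and $y$, the quantity $t^{3/2}e^{\lambda_0t}p_t(x,y)$ has a finite positive limit as $t\to\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{laplace}]
For $0\le t\le\lambda_0$ put $w_t(h)=\widetilde G_{\lambda_0-t}(o,ho)$. This increases to $w_0(h)$ as $t$ decreases to $0$. The point $ho$ is within $(h^{-1}|h')+\Delta$ of $[o,hh'o]$. So the Ancona and Harnack inequalities show that $w_t$ is an $L$-weight, with $L$ independent of $t$.

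Fix $o'\notin\Gamma_0o$. By the Harnack inequality and the local integrability of $G_{\lambda_0}$,
\[
w_t(h)\asymp G_{\lambda_0-t}(o,ho'),\qquad(w_t*w_{t'})(h)\asymp\int_XG_{\lambda_0-t}(o,z)\,G_{\lambda_0-t'}(z,ho')\,dz .
\]
By the resolvent identity, for $t>0$ the integral equals $t^{-1}(G_{\lambda_0}-G_{\lambda_0-t})(o,ho')$ when $t'=0$. When $t'=t$ it equals the derivative of $G_\lambda(o,ho')$ at $\lambda=\lambda_0-t$. Using the local limit theorem for $h=1$, we get
\[
w_t*w_0\le Ct^{-1}w_0,\qquad\sum w_tw_0\asymp\sum w_t^2\asymp t^{-1/2}.
\]
The Green function of $M_\Gamma$ is $\sum_{\gamma\in\Gamma}G_\lambda(o,\gamma o')$. Hence $\sum_\Gamma w_t$ converges if $t>\lambda_0-\lambda_0(M_\Gamma)$, and diverges if $t<\lambda_0-\lambda_0(M_\Gamma)$.

After conjugating, we may assume that $d(o,A_g)\le\Delta$. The products $(g^{-m}|g^n)$ with $m,n\ge1$ are bounded. So by Fekete's lemma there are numbers $\ell_t$ with
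\[
|\log w_t(g^k)+k\ell_t|\le C\quad\text{for all }k\ge1\text{ and all }t .
\]
Thus $\ell_G(g)=\ell_0$ exists, and $\ell_t\to\ell_0$ as $t\to0$. For $t>0$ we have $\ell_t>0$, because $w_t$ is square summable.

Put $\varepsilon_k=\lambda_0-\lambda_0(M_{\ncl{g^k}})\in[0,\lambda_0]$. Theorem \ref{series}(ii), with $v=w_0$, $B=C/t$ and the Dehn system of Lemma \ref{powerDehn}, gives $\varepsilon_k\le Ce^{-k\ell_0}$ for large $k$. For the other direction, fix a small $t_1>0$. If $\varepsilon_k<t\le t_1$, then Theorem \ref{series}(i) gives $w_{t_1}(g^k)\le w_t(g^k)\le Ct$. Hence $\varepsilon_k\ge\min\{t_1,ce^{-k\ell_{t_1}}\}$. Let $k\to\infty$, and then let $t_1\to0$.
\end{proof}

\section{Proof of Theorem \ref{series}(i)}

We start with a familiar way of putting points in general position.

\begin{lemma}\label{connect}
There are $\Delta_1$ and a finite set $F\subset\Gamma_0$, with $|f|\le\Delta_1$ for $f\in F$, such that for all $x_1,x_2,y_1,y_2\in X$ some $f\in F$ satisfies $(fx_i|y_j)_o\le\Delta_1$ for all $i,j$.
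\end{lemma}

\begin{proof}
Take high powers of five elements with pairwise disjoint sets of fixed points at infinity. This gives a constant $b$ and a set $F$ of five elements, each with $|f|>2b+3\Delta$, such that $(f|f')\le b$ and $(f^{-1}|f'^{-1})\le b$ for $f\ne f'$. By (H1), for each $j$ at most one $f$ has $(fo|y_j)_o>b+\Delta$, and for each $i$ at most one $f$ has $(f^{-1}o|x_i)_o>b+\Delta$. Take $f$ with none of these four properties. Then $(fo|fx_i)_o=|f|-(f^{-1}o|x_i)_o>b+2\Delta$, and (H1) gives $(fx_i|y_j)_o\le b+2\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{series}(i)]
Constants may depend on $L$. Put $r=2\Delta_1+3\Delta$ and $R=10(\Delta_1+\Delta)$. Let $\Gamma^*=\{\gamma\in\Gamma:|\gamma|\ge R\}$. Call $\gamma\in\Gamma^*$ \emph{decomposable} if $\gamma=\alpha\beta$ with $\alpha,\beta\in\Gamma^*$ and $(\alpha^{-1}|\beta)\le4\Delta_1+2\Delta$. Let $\mathcal I\subset\Gamma^*$ be the set of elements that are not decomposable. Write
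\[
T=\sum_{\gamma\in\Gamma^*}w(\gamma),\qquad S=\sum_{\gamma\in\mathcal I}w(\gamma),\qquad U=\sum_{\gamma\in\Gamma[r]}w(\gamma).
\]
All three sums are finite, and $T,U>0$. We prove three inequalities between them.

\medskip\noindent\textbf{Step 1.} \emph{We have $T\ge c(Z-C)U$.}

Let $\gamma\in\Gamma[r]$ and $a\in\Gamma_0$. Choose a segment $[y_1,y_2]\subset A_\gamma$ containing the nearest point of $A_\gamma$ to $fao$ for every $f\in F$. By Lemma \ref{connect} there is $f\in F$ such that $b=fa$ has $(bo|y_j)_o\le\Delta_1$ for $j=1,2$. Then
\[
d(bo,A_\gamma)\ge(y_1|y_2)_{bo}\ge|b|-2\Delta_1 .
\]
Put $\eta=b^{-1}\gamma b\in\Gamma$. By (H3),
\[
2|b|+|\gamma|\ge|\eta|=d(bo,\gamma bo)\ge2|b|+|\gamma|-C .
\]
So the cancellation in the product $b^{-1}\gamma b$ is bounded, and $w(\eta)\ge c\,w(a)^2w(\gamma)$. Also $\eta\in\Gamma^*$, unless $a$ lies in a fixed finite set.

The point $b^{-1}o$ lies at bounded distance from $[o,\eta o]$, and $2|b|$ differs from $|\eta|-\ell(\eta)$ by a bounded amount. So $\eta$ determines $b$, and hence $(a,\gamma)$, up to boundedly many choices. Summing over $(a,\gamma)$ proves the inequality. In particular $Z<\infty$.

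\medskip\noindent\textbf{Step 2.} \emph{We have $U\ge cST$.}

Let $\alpha\in\mathcal I$ and $\gamma\in\Gamma^*$. Apply Lemma \ref{connect} to the points $\gamma^{\pm1}o$ and $\alpha^{\pm1}o$. The element $\beta=f\gamma f^{-1}\in\Gamma$ then satisfies $(\beta^{\pm1}|\alpha^{\pm1})\le2\Delta_1$ for all choices of sign, and $|\beta|\ge R-2\Delta_1$. Put $\eta=\alpha\beta\ne1$. Then $w(\eta)\ge c\,w(\alpha)w(\gamma)$.

Both $(\alpha|\eta)=|\alpha|-(\alpha^{-1}|\beta)$ and $(\eta^{-1}|\beta^{-1})=|\beta|-(\alpha^{-1}|\beta)$ exceed $2\Delta_1+2\Delta$, while $(\alpha|\beta^{-1})\le2\Delta_1$. Two applications of (H1) give $(\eta|\eta^{-1})\le2\Delta_1+2\Delta$. Now $|\eta^2|=2|\eta|-2(\eta|\eta^{-1})$. Comparing (H3) for $\eta$ and for $\eta^2$, we get $d(o,A_\eta)\le r$. So $\eta\in\Gamma[r]$.

It remains to bound the number of pairs $(\alpha,\gamma)$ that give the same $\eta$. The point $\alpha o$ is within $2\Delta_1+\Delta$ of $[o,\eta o]$. Suppose that $\alpha'\in\mathcal I$ has the same property, and that $|\alpha'|\ge|\alpha|+R$. Then $\alpha^{-1}\alpha'\in\Gamma^*$, and the triangle inequality gives $(\alpha^{-1}|\alpha^{-1}\alpha')\le4\Delta_1+2\Delta$. So $\alpha'$ is decomposable, a contradiction. Hence the possible points $\alpha o$ lie in a set of bounded diameter. Since $\eta$, $\alpha$ and $f$ determine $\gamma$, the number of pairs is bounded.

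\medskip\noindent\textbf{Step 3.} \emph{There is $C_1$ such that $T\le2S$ whenever $S\le1/(4C_1)$.}

If $\gamma=\alpha\beta$ is a decomposition, then $|\alpha|,|\beta|\le|\gamma|-1$ and $w(\gamma)\le C_1w(\alpha)w(\beta)$. Let $T_n$ be the part of $T$ coming from elements with $|\gamma|\le n$. Then $T_0=0$ and $T_{n+1}\le S+C_1T_n^2$. If $S\le1/(4C_1)$, induction gives $T_n\le2S$ for all $n$.

\medskip
We now combine the steps. We may assume that $Z$ exceeds any given constant, since otherwise the conclusion is trivial. Steps 1 and 2 give $T\ge cZU\ge c'ZST$, and so $S\le C/Z$. Step 3 then gives $T\le C/Z$. Using Step 1 again, we find that $U\le C/Z^2$. Since $\Gamma[\Delta]\subset\Gamma[r]$, this completes the proof.
\end{proof}

\section{Auxiliary lemmas}

A tuple $(b_1,\dots,b_m)$ of elements of $\Gamma_0$ determines a \emph{path} in $\mathcal C$. Its vertices are $x_0=o$ and $x_i=b_1\cdots b_io$, and its $i$th \emph{side} is $[x_{i-1},x_i]$. We call the path \emph{taut} if, whenever $j\ge i+2$, the $i$th and $j$th sides are at distance greater than $j-i+1$. The proof of the next lemma follows the usual proof of the Morse lemma \cite[III.H.1.7]{BH}.

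\begin{lemma}\label{taut}
There is $\Delta_2$ such that, if a subpath of a taut path has endpoints $y$ and $y'$, then $[y,y']$ lies within $\Delta_2$ of this subpath.
\end{lemma}

\begin{proof}
Let $r$ be the greatest distance from a point of $[y,y']$ to the subpath, and let it be attained at $p$. Let $p_-$ and $p_+$ be the points of $[y,y']$ at distance $2r$ from $p$ on either side, or the endpoints if these are nearer. Let $y_\pm$ be points of the subpath nearest to $p_\pm$. Then $d(y_-,y_+)\le6r$. By tautness, the portion of the subpath between $y_-$ and $y_+$ consists of at most $6r+2$ segments. Adding $[p_-,y_-]$ and $[y_+,p_+]$, we get a broken geodesic from $p_-$ to $p_+$ with at most $6r+4$ sides, which stays at distance at least $r$ from $p$. By slimness of triangles, $r\le\Delta\lceil\log_2(6r+4)\rceil$. This bounds $r$.
\end{proof}

A partition of $\{1,\dots,M\}$ is \emph{non-crossing} if there are no $i<j<i'<j'$ with $i,i'$ in one block and $j,j'$ in another. These partitions are counted by the Catalan numbers, so there are at most $4^M$ of them. Given $b_1,\dots,b_M$, the \emph{entries} of a block are the elements $b_i$ with $i$ in the block, taken in increasing order of $i$.

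\begin{lemma}\label{cut}
For each $L$ there is $C_2$ with the following property. Let $w$ be an $L$-weight, let $(\mathcal R,K)$ be a Dehn system for $\Gamma$, and let $\gamma\in\Gamma\setminus\{1\}$. Then there are integers $n\ge1$ and $0\le n'\le n$, a factorisation $\gamma=b_1\cdots b_M$ with $M=2n+2n'+1$, and a non-crossing partition of $\{1,\dots,M\}$ into
\begin{enumerate}[(a)]
\item $n$ blocks whose entries have products $\rho_1,\dots,\rho_n\in\mathcal R$;
\item $n'$ blocks whose entries $a_1,\dots,a_k$ satisfy $k\ge3$, $a_1\cdots a_k=1$ and $(a_k^{-1}|a_1)\le2\Delta$;
\item one block whose entries have product $1$;
\end{enumerate}
such that
\[
w(\gamma)\le e^{C_2M}\prod_{j=1}^ne^{C_2K(\rho_j)}\prod_{i=1}^Mw(b_i).
\]
\end{lemma}

\begin{proof}
We first describe the basic operation. Let $z$ and $z'$ be points of a path, with $z'$ not before $z$. Let $h,h'\in\Gamma_0$ satisfy $d(z,ho)\le r$ and $d(z',h'o)\le r$. Insert $ho$ as a new vertex on the side containing $z$, and $h'o$ on the side containing $z'$. Each insertion replaces an entry $b$ by two entries with product $b$. The first new vertex is within $r$ of the side that it subdivides. The second is within $2r$ of the side that it subdivides; here we use convexity if $z$ and $z'$ lay on the same side. By (H1) and the definition of a weight, the product of the weights of the entries decreases by a factor of at most $e^{L(2+3r)}$. We now remove the entries between the two new vertices, whose product is $h^{-1}h'$, and declare them a block. If this block has $k$ entries, then the length of the tuple changes by $2-k$.

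Start with the tuple $(\gamma)$. While the product $\gamma'$ of the current tuple is not $1$, perform one of the following moves.

\medskip\noindent\textbf{Case 1: the path is taut.} Take $a,\rho,x,y$ for $\gamma'$ from the definition of a Dehn system. By Lemma \ref{taut}, $x$ is within $\Delta_2$ of a point $z$ of the path. By convexity, $y$ is within $\Delta_2$ of $[z,\gamma'o]$. By Lemma \ref{taut} again, $y$ is within $2\Delta_2$ of a point $z'$ of the path which is not before $z$. Apply the operation with $h=a$, $h'=a\rho$ and $r=K(\rho)+2\Delta_2$. The block is of type (a). The remaining tuple has product $a\rho^{-1}a^{-1}\gamma'\in\Gamma$, which is shorter than $\gamma'$ by \eqref{shorten}.

\medskip\noindent\textbf{Case 2: the path is not taut.} There are points $y$ on the $i$th side and $y'$ on the $j$th side with $d(y,y')\le k$, where $k=j-i+1\ge3$. The triangle with vertices $y,x_i,x_{j-1}$ contains a point within $\Delta$ of all three of its sides. By (H2), some $ho$ is within $2\Delta$ of all three. So $ho$ is within $2\Delta$ of the $i$th side of the path and of $[x_i,x_{j-1}]$. By convexity, it is within $2\Delta+k$ of the $j$th side. Apply the operation on these two sides, with $h'=h$ and $r=2\Delta+k$. The block has $k$ entries $a_1,\dots,a_k$ with product $1$, and
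\[
(a_k^{-1}|a_1)=(x_{j-1}|x_i)_{ho}\le2\Delta .
\]
So it is of type (b). The remaining tuple still has product $\gamma'$, and it has fewer entries.

\medskip
Since $\Gamma_0$ is discrete, the process stops, say after $n\ge1$ moves of the first kind and $n'$ of the second. The tuple that remains is the block (c). A move of the first kind lengthens the tuple by at most one, and a move of the second kind shortens it by at least one. The tuple is never empty, so $n'\le n$.

Now regard the removed entries as left in place, but never subdivided again. We obtain a factorisation of $\gamma$ into $M=1+2n+2n'$ entries. Each block is consecutive in the tuple from which it is removed. So no entry of a later block lies between two of its entries, and the partition is non-crossing. The loss of weight is at most $e^{C(1+K(\rho))}$ in Case 1, and at most $e^{Ck}$ in Case 2. The sizes of the blocks add up to $M$, and the stated inequality follows.
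\end{proof}

\section{Proof of Theorem \ref{series}(ii)}

\begin{proof}[Proof of Theorem \ref{series}(ii)]
The hypotheses $w\le v$ and $w*v\le Bv$ give, by induction,
\begin{equation}\label{conv}
w^{*k}\le B^{k-1}v\qquad(k\ge1).
\end{equation}
Put $\theta=\sum_{\rho\in\mathcal R}e^{C_2K(\rho)}v(\rho)$. An element $\gamma$ is determined by its factorisation in Lemma \ref{cut}. So $\sum_{\gamma\in\Gamma\setminus\{1\}}w(\gamma)$ is at most the sum of the upper bound in that lemma over all possible data. Fix $n$, $n'$, the partition and the types of its blocks. The conditions on different blocks are independent, so the sum over $b_1,\dots,b_M$ is a product over the blocks.

By \eqref{conv}, a block of type (a) and size $k$ contributes
\[
\sum_{\rho\in\mathcal R}e^{C_2K(\rho)}w^{*k}(\rho)\le B^{k-1}\theta .
\]
The block of type (c), if its size is $k$, contributes $w^{*k}(1)\le e^LB^{k-1}$.

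In a block of type (b) and size $k$, the $k-2$ middle entries have product $(a_ka_1)^{-1}$. Since $(a_k^{-1}|a_1)\le2\Delta$, we have $v(a_ka_1)\le e^{L(1+2\Delta)}v(a_k)v(a_1)$. So this block contributes at most
\[
e^{L(1+2\Delta)}B^{k-3}\sum_{a_1,a_k}w(a_1)v(a_1)\,w(a_k)v(a_k)\le e^{L(1+2\Delta)}B^{k-2}.
\]

When we multiply these bounds, the exponent of $B$ is $M-n-2n'-1=n$. There are at most $4^M3^M$ choices for the partition and the types, there are $n+1$ choices for $n'$, and $M\le5n$. Hence there is $C_3$, depending only on $L$ and on the action of $\Gamma_0$, such that
\[
\sum_{\gamma\in\Gamma\setminus\{1\}}w(\gamma)\le\sum_{n\ge1}(C_3B\theta)^n .
\]
Take $C\ge\max\{C_2,2C_3\}$ in the statement of the theorem. Then $C_3B\theta\le1/2$, and the series converges.
\end{proof}

\end{document}
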